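\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\LL{\mathbb L}\def\KK{\mathbb K}\def\1{\mathbf 1}
\def\cL{\mathcal L}\def\cF{\mathcal F}\def\cC{\mathcal C}
\newcommand{\pf}[1]{\bigskip\noindent{\bf Proof of #1.}}

\title{Admissible translations and the Bernoulli property\\ of infinitely divisible processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We find the exact rate of decay of dependence that forces a stationary Poissonian infinitely divisible sequence to be isomorphic to an i.i.d.\ sequence. If the two-point functions of its L\'evy measure are $O(\gamma_k)$, with $\gamma_k\downarrow0$ and $\sum\gamma_k/\log k<\infty$, then the sequence is Bernoulli. Whenever the series diverges, one sequence with this decay is deterministic, and another has trivial tail but is not a function of i.i.d.\ variables. The examples can have Poisson marginals or be symmetric $\alpha$-stable. In particular, the Kolmogorov and Bernoulli properties, which coincide for Gaussian sequences, differ for infinitely divisible sequences and for Poisson suspensions. The positive result rests on isomorphism identities with random translations.
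\end{abstract}

\section{Introduction}

Let $G=(G_t)_{t\in\Z}$ be a stationary Gaussian sequence. If its spectral measure is absolutely continuous, then $G$ is a moving average of independent normal variables. By Ornstein's theory it is then \emph{Bernoulli}, that is, isomorphic to an i.i.d.\ sequence. Otherwise $G$ has a nontrivial factor of zero entropy. Hence square summable covariances force the Bernoulli property, and so does a trivial tail $\sigma$-algebra.

We ask what becomes of these two statements in the Poissonian case. Let $X=(X_t)_{t\in\Z}$ be a stationary infinitely divisible sequence without Gaussian part, and let $\nu$ be its L\'evy measure on $\R^\Z$. The role of the covariance is played by
\begin{equation}\label{r}
r_\epsilon(k)=\nu\{x: |x_0|>\epsilon,\ |x_k|>\epsilon\},\qquad \epsilon>0 .
\end{equation}
The problem of reading the ergodic properties of $X$ from $\nu$ goes back to Maruyama \cite{Mar}, and it is solved up to mixing. The sequence is mixing exactly when $r_\epsilon(k)\to0$ for all $\epsilon$, and ergodic exactly when this holds in the Ces\`aro sense \cite{Mar,RZ,Roy}.

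Less is known beyond mixing. Roy \cite{Roy} showed that $X$ is Bernoulli when $\nu$ is dissipative, which is the case if the $r_\epsilon$ are summable. The same holds for systems of independent null recurrent Markov chains \cite{Gra,Kal}. Entropy was studied in \cite{JMRR,JR}. To our knowledge, the decay needed for the Bernoulli property has not been determined, and no infinitely divisible sequence was known to have trivial tail without being Bernoulli.

We settle both questions. Let $\gamma_k\downarrow0$. The bounds $r_\epsilon(k)=O(\gamma_k)$ force $X$ to be Bernoulli if and only if
\begin{equation}\label{test}
\sum_{k\ge2}\frac{\gamma_k}{\log k}<\infty .
\end{equation}
Thus $\gamma_k=k^{-1}(\log k)^{-a}$ suffices for every $a>0$, with no Markov or mixing assumption on $\nu$. As soon as \eqref{test} fails, for instance when $\gamma_k=1/k$, the sequence can be deterministic. It can also have trivial tail without admitting any representation $X_t=\phi((U_{t+i})_{i\in\Z})$ with i.i.d.\ $U_i$. So neither Gaussian statement survives. The test concerns rates of decay; we do not claim a characterization of the individual L\'evy measures that give Bernoulli processes.

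Our starting point is the isomorphism identity of Rosi\'nski \cite{Ros},
\begin{equation}\label{iso}
\E F(X+Z)=\E\big[F(X)\,g(X)\big].
\end{equation}
It holds for an independent translation $Z$ whose law is absolutely continuous with respect to the L\'evy measure of $X$; see also \cite{ER}. As noted in \cite{Ros}, the difficult way to use such an identity is to learn about $X$ from $Z$. That is the direction taken here. We take for $Z$ a path of the L\'evy measure conditioned to be present at time $0$, and we add it to weak i.i.d.\ Poisson noise instead of to $X$. The law of $Z$ is then typically singular to the L\'evy measure of the noise. We prove that an identity of the form \eqref{iso} holds nevertheless, under a condition on the one-point marginals of $Z$, and that it implies the Bernoulli property of $X$.

Several tools are borrowed. Interpolation between L\'evy measures is used as in \cite{HPS}. Bounding a likelihood ratio by the overlap of two independent copies is standard in detection theory \cite{ACHZ}. Janvresse and de la Rue \cite{JR} used the $\bar d$-distance to produce Poisson suspensions of positive entropy. Nested blocks with random spacers go back to the non-Bernoulli $K$-automorphisms of Ornstein and Shields \cite{Orn73,OS}. The additional difficulty here is that one observes an unlabelled superposition of infinitely many trajectories.

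The paper is organized as follows. Section~\ref{s2} states the main results. Section~\ref{s3} gives the two theorems on admissible translations. Section~\ref{s4} constructs the L\'evy measures used for the counterexamples. Section~\ref{s5} contains the proofs. Throughout,
\[
\Phi(r)=\frac{r}{\log(e+1/r)},\qquad \Phi(0)=0 .
\]
This function is increasing, and $\Phi(cr)\le C_c\Phi(r)$ for each $c>0$.

\section{L\'evy measures and the Bernoulli property}\label{s2}

\subsection{Definitions and preliminaries}

A \emph{factor of i.i.d.} is a sequence equal in law to $(\phi((U_{t+i})_{i\in\Z}))_{t\in\Z}$, with $U_i$ i.i.d.\ and $\phi$ measurable. I.i.d.\ variables may have any law, so Bernoulli systems may have infinite entropy. A system is \emph{Kolmogorov} if it has a sub-$\sigma$-algebra whose translates are nested, generate everything, and have trivial intersection. For two laws on $n$-tuples, $\bar d_n$ is the minimum of $n^{-1}\E\,\#\{t:y_t\ne y_t'\}$ over all couplings. We write $H$ for Shannon entropy and $D(\cdot\|\cdot)$ for relative entropy. We use three known facts.

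\begin{itemize}
\item[(F1)] (Ornstein \cite{Orn}) Factors of Bernoulli systems are Bernoulli. A system generated by an increasing sequence of Bernoulli factors is Bernoulli.
\item[(F2)] (Shields \cite{Sh79}, \cite[Section IV.1]{Sh96}) Let $Y$ be a stationary finite-valued sequence, and let $Y^{[M]}$ be the concatenation of independent copies of $(Y_0,\dots,Y_{M-1})$. If $\sup_{j\ge1}\bar d_{jM}(Y,Y^{[M]})\to0$ as $M\to\infty$, then $Y$ is a factor of i.i.d.
\item[(F3)] (Marton \cite{Marton}) If $\mu$ is a product law on $n$-tuples, then $\bar d_n(\mu',\mu)^2\le D(\mu'\|\mu)/(2n)$ for every law $\mu'$.
\end{itemize}

Let $T$ be an invertible measure preserving map of a standard $\sigma$-finite space $(S,\mathcal S,\mathsf n)$. Its \emph{Poisson suspension} is the induced action of $T$ on a Poisson random measure $N$ with intensity $\mathsf n$.

By \cite[Theorem 2.8]{Ros}, a stationary Poissonian infinitely divisible sequence $X$ has a unique, hence shift invariant, L\'evy measure $\nu$. The spectral representation \cite[Proposition 2.10]{Ros} exhibits $X$ as a factor of the suspension of the shift on $(\R^\Z,\nu)$.

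\subsection{The integral test}

\begin{theorem}\label{A}
Let $X$ be a stationary Poissonian infinitely divisible sequence. If
\[
\sum_{k\ge1}\Phi(r_\epsilon(k))<\infty\quad\text{for every }\epsilon>0,
\]
then $X$ is Bernoulli.
\end{theorem}

\begin{theorem}\label{B}
Let $\gamma_k\downarrow0$ and $\sum_{k\ge2}\gamma_k/\log k=\infty$. Let $\varrho$ be either $\lambda\delta_1$ with $0<\lambda\le10^{-4}$, or $|v|^{-1-\alpha}dv$ with $0<\alpha<2$. There exist stationary Poissonian infinitely divisible sequences with one-dimensional L\'evy measure $\varrho$ and with
\[
r_\epsilon(k)\le\varrho\{|v|>\epsilon\}\,\gamma_k,\qquad k\ge1,\ \epsilon>0,
\]
of each of the following two kinds:
\begin{itemize}
\item[\rm(a)] $X$ has zero entropy, so that $X_0$ is a function of $(X_t)_{t<0}$;
\item[\rm(b)] $\bigcap_n\sigma(X_t:|t|>n)$ is trivial, but $X$ is not a factor of i.i.d.
\end{itemize}
For the first choice of $\varrho$, the $X_t$ are Poisson with mean $\lambda$ and $0\le{\rm Cov}(X_0,X_k)\le\lambda\gamma_k$. For the second, $X$ is a symmetric $\alpha$-stable process.
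\end{theorem}

\begin{corollary}\label{C}
Let $\gamma_k\downarrow0$. The following are equivalent:
\begin{itemize}
\item[\rm(i)] $\sum_{k\ge2}\gamma_k/\log k<\infty$;
\item[\rm(ii)] every stationary Poissonian infinitely divisible sequence with $r_\epsilon(k)=O(\gamma_k)$ for all $\epsilon$ is Bernoulli;
\item[\rm(iii)] every such sequence with trivial tail is Bernoulli;
\item[\rm(iv)] every nonconstant such sequence has positive entropy.
\end{itemize}
\end{corollary}

\begin{example}
If $X$ is nonnegative and square integrable, then $r_\epsilon(k)\le\epsilon^{-2}{\rm Cov}(X_0,X_k)$. So $X$ is Bernoulli when $\sum_k\Phi({\rm Cov}(X_0,X_k))<\infty$.

If $X_t=\int f_t\,dM$, where $M$ is a symmetric $\alpha$-stable random measure with control measure $m$, then $r_\epsilon(k)=c_\alpha\epsilon^{-\alpha}\int(|f_0|\wedge|f_k|)^\alpha dm$. So $X$ is Bernoulli when $\sum_k\Phi\big(\int(|f_0|\wedge|f_k|)^\alpha dm\big)<\infty$.
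\end{example}

The same arguments apply to suspensions.

\begin{theorem}\label{D}
{\rm(a)} Suppose that $\mathsf n(A)<\infty$, $\bigcup_kT^kA=S$ and $\sum_k\Phi(\mathsf n(A\cap T^{-k}A))<\infty$. Then the Poisson suspension of $T$ is Bernoulli.

{\rm(b)} There is a conservative ergodic transformation preserving an infinite measure whose Poisson suspension is Kolmogorov but not Bernoulli.
\end{theorem}

\section{Admissible translations of Poisson noise}\label{s3}

Let $\LL$ be a countable set, and let $P^\delta=(P_x)_{x\in\LL}$ be i.i.d.\ Poisson variables with mean $\delta$. We identify subsets of $\LL$ with their indicator functions. A random set $Z\subset\LL$, independent of $P^\delta$, is \emph{$\delta$-admissible} if $\cL(P^\delta+Z)\ll\cL(P^\delta)$.

For a finite set $\Lambda$, iterating the simplest case of \eqref{iso} gives
\begin{equation}\label{isoP}
\E F(P^\delta+\Lambda)=\E\Big[F(P^\delta)\prod_{x\in\Lambda}\frac{P_x}{\delta}\Big].
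\end{equation}
Thus finite random sets are admissible. The next theorem covers infinite sets, whatever their dependence structure.

\begin{theorem}\label{adm}
If $\sum_{x\in\LL}\Phi(\P(x\in Z))<\infty$, then $Z$ is $\delta$-admissible for every $\delta>0$.
\end{theorem}

Now consider a suspension and disjoint sets $A_1,\dots,A_d\subset S$ with $\theta_a:=\mathsf n(A_a)\in(0,\infty)$. Put $\LL=\Z\times\{1,\dots,d\}$ and
\[
Y_{t,a}=N(T^{-t}A_a),\qquad \Lambda(\omega)=\{(t,a):T^t\omega\in A_a\}.
\]
Let $Z^a$ be the set $\Lambda(\omega)$, with $\omega$ drawn from $\mathsf n(\,\cdot\cap A_a)/\theta_a$. These are the translations that appear in the abstract Dynkin isomorphism for $Y$ \cite[Proposition 4.7]{Ros}.

\begin{theorem}\label{ber}
If each $Z^a$ is $\delta$-admissible for every $\delta>0$, then the sequence $(Y_{t,\cdot})_{t\in\Z}$ is Bernoulli.
\end{theorem}

\begin{remark}
Theorem \ref{adm} is sharp as well. If \eqref{test} fails, the construction behind Theorem \ref{B} gives a set $Z\subset\Z$ with $\P(k\in Z)\le\gamma_{|k|}$ for $k\ne0$. By Theorem \ref{ber}, this set is not $\delta$-admissible for some $\delta$.
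\end{remark}

\section{L\'evy measures built from nested blocks}\label{s4}

\subsection{The construction}

For each $s\ge1$, let $\cC_s$ be a family of nonempty subsets of $\{0,\dots,D_s-1\}$, called \emph{patterns}, and let $\pi_s$ be a probability on $\cC_s$. Put $L_0=1$, $L_s=10D_sL_{s-1}$, and
\[
\kappa_s(h)=\sum_{g\in\cC_s}\pi_s(g)\frac{|g\cap(g+h)|}{|g|}.
\]
A \emph{type} of stage $s$ is a sequence $\tau=(g_1,\dots,g_s)$ with $g_i\in\cC_i$. The only type of stage $0$ is $\emptyset$. Let $R_s$ be the number of types of stage $s$, and put
\[
|\tau|=\prod_i|g_i|,\qquad u_\tau=|\tau|^{-1}\prod_i\pi_i(g_i).
\]
Then $\sum|\tau|u_\tau=1$, the sum being over the types of any one stage.

A \emph{block} of type $\emptyset$ anchored at $t$ is the point $t$. A block of type $\tau=(\tau',g)$ and stage $s$, anchored at $t$, consists of $|g|$ blocks of type $\tau'$, its \emph{children}. They are anchored at
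\begin{equation}\label{child}
t+L_{s-1}(10a+\zeta_a),\qquad a\in g .
\end{equation}
In the \emph{rigid model} all $\zeta_a$ are zero. In the \emph{flexible model} they are independent fair $\{0,1\}$-valued coins, independent of the coins inside the children.

The block contains $|\tau|$ points, all in its \emph{range} $[t,t+L_s)$. Two properties follow from \eqref{child} by induction.
\begin{itemize}
\item[(B1)] Inside any block, the ranges of distinct descendants of stage $s$ are more than $8L_s$ apart.
\item[(B2)] In the flexible model, a block of stage $s$ with given type and anchor contains any given point with probability at most $2^{-s}$.
\end{itemize}
For (B2), note that the possible ranges of the children, over all $(a,\zeta_a)$, are disjoint.

Let $\KK$ be the countable set of all pairs $(\tau,t)$. We identify a block with the subset of $\KK$ that lists the types and anchors of the block and all its descendants. For $\Lambda\subset\KK$ put $\Lambda^0=\{t:(\emptyset,t)\in\Lambda\}$. Define
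\[
\nu^{(s)}=\sum_{\tau\text{ of stage }s}\ \sum_{t\in\Z}u_\tau\,\cL(\text{block of type $\tau$ anchored at $t$}).
\]

\begin{proposition}\label{exist}
There is a shift invariant L\'evy measure $\bar\nu$ on the subsets of $\KK$ with the following property: for each finite $I\subset\KK$, the images of $\bar\nu$ and $\nu^{(s)}$ under $\Lambda\mapsto\Lambda\cap I$ agree off the empty set for all large $s$. It satisfies $\bar\nu\{(\tau,t)\in\Lambda\}=u_\tau$. Almost every $\Lambda$ is an increasing union of blocks of all stages.

Moreover, for $k\neq0$, $r(k):=\bar\nu\{0,k\in\Lambda^0\}$ vanishes unless $|k-10L_{s-1}h|<2L_{s-1}$ for some $s\ge1$ and $0<|h|<D_s$. In that case $r(k)\le\kappa_s(h)$.
\end{proposition}

Let $\varrho$ be as in Theorem \ref{B}, and let $N$ be a Poisson random measure with intensity $\varrho\otimes\bar\nu$. We call its atoms $(v,\Lambda)$ \emph{particles}. Define
\begin{equation}\label{X}
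X_t=\lim_{\epsilon\downarrow0}\int_{\{|v|>\epsilon\}}v\,\1\{t\in\Lambda^0\}\,N(dv,d\Lambda).
\end{equation}
This is a stationary infinitely divisible sequence with $r_\epsilon(k)=\varrho\{|v|>\epsilon\}r(k)$. It has Poisson marginals for the first choice of $\varrho$, and it is symmetric $\alpha$-stable for the second. Given a Borel set $B$ with $\lambda:=\varrho(B)<\infty$, put
\begin{equation}\label{W}
W_{\tau,t}=N\big(B\times\{\Lambda\ni(\tau,t)\}\big),\qquad Y_t=W_{\emptyset,t}.
\end{equation}
The variable $W_{\tau,t}$ is Poisson with mean $\lambda u_\tau$.

\begin{example}
Theorem \ref{A} requires no randomness along the trajectories. Take the rigid model with patterns $\{0,d_s\}$, where $d_s$ is uniform on $\{1,\dots,p_s\}$ and $\sum_s2^s/\log p_s<\infty$. On the lags belonging to stage $s$ we have $r(k)\le1/p_s$, and these $r(k)$ add up to $2^{s-1}$. So $\sum_kr(k)=\infty$ and $\sum_k\Phi(r(k))<\infty$, and $X$ is Bernoulli.

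Now freeze the $d_s$ at any values. Then $Y$ is a function of $(W_{\tau,t})_t$ for a single type $\tau$ with $u_\tau=2^{-s}$. Letting $s\to\infty$ shows that $Y$ has zero entropy.
\end{example}

\subsection{Choice of the patterns}

\begin{lemma}\label{code}
Let $\gamma(h)\downarrow0$ with $\sum_{h\ge2}\gamma(h)/\log h=\infty$, and let $K\ge1$ be an integer. There are a finite family $\cC$ of finite subsets of $\Z_+$ and a probability $\pi$ on $\cC$ such that
\begin{itemize}
\item[\rm(P1)] $\sum_g\pi(g)\,|g\cap(g+h)|/|g|\le\gamma(|h|)$ for $h\ne0$;
\item[\rm(P2)] $|g\cap(g'+h)|\le20$ for all $g,g'\in\cC$ and $h\in\Z$, unless $g=g'$ and $h=0$;
\item[\rm(P3)] $|g|\ge K$ for all $g\in\cC$, and $\sum_ge^{-|g|/K}\le1/K$.
\end{itemize}
\end{lemma}

Put $\eta_s=2^{-s-3}$. We call $(\cC_s)$ \emph{separated} if each $\cC_s$ satisfies (P2) and (P3) with a constant $K_s$ such that
\begin{equation}\label{Ks}
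K_s\ge\frac{160}{\eta_s},\qquad K_s\ge\frac{R_{s-1}L_{s-1}}{\eta_s},\qquad xe^{-\eta_sx/160}\le1\ \text{ for }x\ge K_s .
\end{equation}
These conditions only ask that $K_s$ be large in terms of the earlier stages.

The next proposition says that the blocks of a high stage carry almost no entropy, and that resampling them nevertheless changes most of $Y$.

\begin{proposition}\label{key}
Let $(\cC_s)$ be separated.
\begin{itemize}
\item[\rm(a)] In both models, $\sum_{\tau\text{ of stage }s}H(W_{\tau,0})\le(\lambda+2)\eta_s$ for $s\geq1$.
\item[\rm(b)] Consider the flexible model with $\lambda\le10^{-4}$. Let $V_{k,n}$ be the array of all $W_{\tau,t}$ with $\tau$ of stage $k$ and $-L_k\le t<n+L_k$. If $N,N'$ are coupled so that $V_{k,n}$ and $V'_{k,n}$ are independent, then
\[
\sum_{t=0}^{n-1}\P(Y_t\ge1,\ Y_t'\ge1)\le\Big(\frac\lambda4+\lambda^2\Big)n+2\lambda L_k .
\]
\end{itemize}
\end{proposition}

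For finite $I\subset\Z$, let $\cF_I$ be generated by the image of $N$ under $(v,\Lambda)\mapsto(v,\Lambda^0\cap I)$, with empty traces discarded. For infinite $I$, let $\cF_I$ be generated by the $\cF_J$ with $J\subset I$ finite. The variable $X_t$ is $\cF_{\{t\}}$-measurable.

\begin{proposition}\label{tail}
In the flexible model, $\bigcap_n\cF_{\{|t|>n\}}$ is trivial.
\end{proposition}

\section{Proofs}\label{s5}

\pf{Theorem \ref{adm}}
Sites with $\P(x\in Z)=0$ can be ignored, and we may assume that infinitely many remain. List them as $x_1,x_2,\dots$ so that $p_k=\P(x_k\in Z)$ is nonincreasing. Put $\ell_k=\log(e+1/p_k)$, so that $\ell_k\uparrow\infty$, and let $Z_k=Z\cap\{x_1,\dots,x_k\}$.

By assumption, $\sum_k\ell_k^{-1}\1\{x_k\in Z\}<\infty$ a.s. Kronecker's lemma gives $|Z_k|/\ell_k\to0$ a.s. Let $b=1+1/\delta$. The events
\[
\Omega_C=\Big\{|Z_k|\le C+\frac{\ell_k}{2\log b}\ \text{ for all }k\Big\}
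\]
therefore increase to an event of probability one as $C\to\infty$.

Consider the measure $Q_C=\P(P^\delta+Z\in\cdot\,,\ \Omega_C)$. By \eqref{isoP}, its density with respect to $\cL(P^\delta)$ on the first $k$ coordinates is
\[
f_k=\E_Z\Big[\1_{\Omega_C}\prod_{x\in Z_k}\frac{P_x}\delta\Big].
\]
Let $Z'$ be an independent copy of $Z$. Since $\E(P_x/\delta)=1$ and $\E(P_x/\delta)^2=b$, we have
\[
\E f_k^2\le\E\big[\1_{\Omega_C}\,b^{|Z_k\cap Z_k'|}\big].
\]
Split according to the largest $j$ with $x_j\in Z_k\cap Z_k'$. For a given $j$ this has probability at most $p_j^2$, and the overlap is then at most $|Z_j|$. Hence
\[
\E f_k^2\le1+b^C\sum_jp_j^2\,(e+1/p_j)^{1/2}.
\]
The series converges, because its terms are $O(p_j^{3/2})=O(\Phi(p_j))$. So the martingale $(f_k)$ is bounded in $L^2$, and $Q_C\ll\cL(P^\delta)$. Now let $C\to\infty$. \qed

\pf{Theorem \ref{ber}}
Fix $\delta>0$, write $P=P^\delta$, and order $\LL$ lexicographically. For $0\le\ell\le\infty$ put
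\[
J^a_\ell=\{(t,a')<(0,a):\ t\ge-\ell\}.
\]
Let $g^a$ be the density of $\cL(P+Z^a)$ with respect to $\cL(P)$. The coordinates of $P$ are independent, so the density of $\cL(P+Z^a\cap J_\ell^a)$ is
\[
g^a_\ell=\E\big[g^a\mid P_x,\ x\in J_\ell^a\big].
\]
By martingale convergence,
\[
e(\ell):=\sum_a\theta_a\|g^a_\infty-g^a_\ell\|_1\longrightarrow0 .
\]
Also $\|g^a_t-g^a_\ell\|_1\le\|g^a_\infty-g^a_\ell\|_1$ for $t\ge\ell$.

Let $n$ be a multiple of $M$. Split $I=[0,n)\times\{1,\dots,d\}$ into consecutive windows $I_j$ of time length $M$. Let $\nu_1$ be the image of $\mathsf n$ under $\omega\mapsto\Lambda(\omega)\cap I$. Let $\nu_0$ be the sum over $j$ of its images under $\omega\mapsto\Lambda(\omega)\cap I_j$. In both cases the empty set is discarded, so the measures are finite.

For $0\le s\le1$, let $Y^s$ be compound Poisson with L\'evy measure $(1-s)\nu_0+s\nu_1$, independent of $P$. On $I$, the process $Y^1$ has the law of $Y$, and $Y^0$ has the law of $Y^{[M]}$.

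Let $F$ be a function of the coordinates in $I$ that changes by at most $1$ when the values at a single time are changed. Such an $F$ is bounded. Put $F_s(y)=\E F(y+Y^s)$. Then
\begin{equation}\label{der}
\frac{d}{ds}\E F(P+Y^s)=\int\E\big[F_s(P+\Lambda)-F_s(P)\big]\,(\nu_1-\nu_0)(d\Lambda).
\end{equation}
Write $\nabla_xF_s(y)=F_s(y+\{x\})-F_s(y)$, so that $|\nabla_xF_s|\le1$. Adding the points of $\Lambda$ in increasing order gives
\[
F_s(P+\Lambda)-F_s(P)=\sum_{x\in\Lambda}\nabla_xF_s\big(P+\{y\in\Lambda:y<x\}\big).
\]

Consider the term with $x=(t,a)$. By stationarity, $\nu_1\{x\in\Lambda\}=\theta_a$. Given $x\in\Lambda$, the set $\{y\in\Lambda:y<x\}$ has under $\nu_1$ the law of $Z^a\cap J^a_t$ shifted by $t$. The same is true under $\nu_0$, with $J^a_{\bar t}$ in place of $J^a_t$, where $\bar t=t\bmod M$. The law of $P$ is shift invariant. So this term contributes at most $\theta_a\|g^a_t-g^a_{\bar t}\|_1$ in absolute value to \eqref{der}. Summing over $x$ and integrating over $s$, we obtain
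\[
\big|\E F(P+Y^1)-\E F(P+Y^0)\big|\le\frac nM\sum_{\ell<M}e(\ell).
\]

By Kantorovich duality, $\bar d_n(P+Y^1,P+Y^0)\le M^{-1}\sum_{\ell<M}e(\ell)$. Adding $P$ changes the values at a given time with probability at most $d\delta$. Thus
\[
\bar d_n(Y,Y^{[M]})\le2d\delta+\frac1M\sum_{\ell<M}e(\ell),
\]
uniformly over multiples $n$ of $M$. Let $M\to\infty$ and then $\delta\to0$.

The bound persists when all coordinates are truncated at a level $m$. By (F2), each truncation is a factor of i.i.d. The truncations generate an increasing sequence of factors, so $Y$ is Bernoulli by (F1). \qed

\pf{Theorems \ref{A} and \ref{D}(a)}
Let $\mathsf n(A)<\infty$ and $\sum_k\Phi(\mathsf n(A\cap T^{-k}A))<\infty$. For any finite partition $A_1,\dots,A_d$ of $A$ into non-null sets,
\[
\P\big((t,a')\in Z^a\big)\le\mathsf n(A\cap T^{-t}A)/\theta_a .
\]
By Theorems \ref{adm} and \ref{ber}, the corresponding counting sequence is Bernoulli. Take increasingly fine partitions that generate the measurable subsets of $A$. By (F1), the factor $\mathcal G(A)$ generated by the restrictions of $N$ to the sets $T^{-t}A$ is Bernoulli. If these sets cover $S$, then $\mathcal G(A)$ is the whole suspension. This proves Theorem \ref{D}(a).

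For Theorem \ref{A}, apply this to the shift on $(\R^\Z,\nu)$ and the sets $A^j=\{|x_0|>1/j\}$. The factors $\mathcal G(A^j)$ increase with $j$. The variable $X_0$ is a limit in probability of compensated sums of $x_0$ over the atoms of $N$ in $A^j$. So $X$ is measurable with respect to the join of these factors, and it is Bernoulli by (F1). \qed

\pf{Proposition \ref{exist}}
Under $\nu^{(s+1)}$, the children of type $\tau'$ anchored at a given $t$ have total intensity $\sum_g|g|\,u_{(\tau',g)}=u_{\tau'}$. Each child has the law of a block of that type.

Let $I\subset\KK$ be finite. Take $s$ so large that $I$ involves only stages at most $s$, and times in an interval of length $8L_s$. By (B1), at most one child of a block of stage $s+1$ meets $I$. Hence $\nu^{(s+1)}$ and $\nu^{(s)}$ have the same nonempty traces on $I$.

The limiting traces form a consistent family of finite dimensional L\'evy measures. By \cite[Theorem 2.8]{Ros}, this family extends uniquely to a L\'evy measure $\bar\nu$, which is shift invariant by uniqueness. The existence of parents and children, and property (B1), are statements about finite traces. They therefore hold $\bar\nu$-a.e. By (B1), any two elements of $\Lambda$ have a common ancestor.

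The restriction of $\bar\nu$ to $\{0\in\Lambda^0\}$ is a probability. Under it, the pattern $g_s$ has law $\pi_s$, and the index $a_s$ of the child containing $0$ is uniform in $g_s$. Suppose that $k\in\Lambda^0$, $k\ne0$. Let $s$ be the lowest stage at which $0$ and $k$ lie in one block. Then $k$ lies in a child with index $a_s+h$, where $0<|h|<D_s$ and $|k-10L_{s-1}h|<2L_{s-1}$. This forces $8L_{s-1}<|k|<L_s$, so $k$ determines both $s$ and $h$. Hence $r(k)\le\P(a_s+h\in g_s)=\kappa_s(h)$. \qed

\pf{Lemma \ref{code}}
Fix a large $j_0$. For $j\ge j_0$ write $D=2^j$ and $m=m_j=4Kj$. Let $\cC^j$ consist of $D^4$ independent uniformly chosen $m$-element subsets of $\{0,\dots,D-1\}$, independently over $j$. Any $c$ given sites belong to such a set with probability at most $(m/D)^c$. We bound the probabilities of three bad events at level $j$.

\emph{First event.} For $h\ne0$, the variable $|g\cap(g+h)|$ lies in $[0,m]$ and has mean at most $m^2/D$. By Chebyshev's inequality, its average over $\cC^j$ exceeds $2m^2/D$ with probability at most $D^{-2}$. Summing over $0<h<D$, with probability at least $1-1/D$ we have
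\begin{equation}\label{flat}
D^{-4}\sum_{g\in\cC^j}\frac{|g\cap(g+h)|}{m}\le\frac{2m}{D}\qquad\text{for all }h\ne0 .
\end{equation}

\emph{Second event.} Let $g\in\cC^j$, and let $g'$ be another of the sets chosen at a level at most $j$. Then $\P(|g\cap(g'+h)|\ge10)\le(m^2/D)^{10}$. There are at most $2D^8$ such pairs and $2D$ relevant shifts. The total probability is at most $4m^{20}/D$.

\emph{Third event.} If $|g\cap(g+h)|\ge19$ with $h\ne0$, then $g$ contains ten disjoint pairs $\{x,x+h\}$. This has probability at most $D^{10}(m/D)^{20}$. The total over $g\in\cC^j$ and $0<h<D$ is at most $m^{20}/D^5$.

These bounds are summable in $j$. For large $j_0$ we can therefore fix a realization in which \eqref{flat} holds at all levels and (P2) holds for $\bigcup_j\cC^j$. In particular all the chosen sets are distinct. Property (P3) also holds for large $j_0$, because
\[
\sum_ge^{-|g|/K}=\sum_{j\ge j_0}(2/e)^{4j}.
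\]

It remains to choose $\pi$. Put $w_j=\gamma(2^j)-\gamma(2^{j+1})$ and $\epsilon_j=w_j2^j/(2m_j)$. Since $\gamma\downarrow0$,
\[
\sum_{h\ge2}\frac{\gamma(h)}{\log h}\le C\sum_{i\ge1}\gamma(2^i)\frac{2^i}{i}
=C\sum_{j\ge1}w_j\sum_{i=1}^j\frac{2^i}i\le C'\sum_{j\ge1}w_j\frac{2^j}j .
\]
Thus $\sum_j\epsilon_j=\infty$. Choose $j_1$ with $\Sigma:=\sum_{j=j_0}^{j_1}\epsilon_j\ge1$. Let $\cC=\bigcup_{j=j_0}^{j_1}\cC^j$, and give each $g\in\cC^j$ the probability $\epsilon_j2^{-4j}/\Sigma$. Level $j$ contributes to the sum in (P1) only if $2^j>|h|$. By \eqref{flat}, that sum is at most $\sum_{j:\,2^j>|h|}w_j\le\gamma(|h|)$. \qed

\pf{Proposition \ref{key}}
(a) Let $\tau=(\tau',g)$ have stage $s$, and put $q=e^{-|g|/K_s}\le1/2$. Gibbs' inequality against the geometric law with ratio $q$ gives
\[
H(W_{\tau,0})\le\lambda u_\tau\log\frac1q+\log\frac1{1-q}\le\frac{\lambda u_\tau|\tau|}{K_s}+2q .
\]
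By (P3) and \eqref{Ks}, the sum over $\tau$ is at most $(\lambda+2R_{s-1})/K_s\le(\lambda+2)\eta_s$.

\medskip
(b) Only particles with $v\in B$ are considered. Define the sets of tolerated displacements by
\[
E_0=\{0\},\qquad F_s=E_{s-1}+\{0,L_{s-1}\},\qquad E_s=F_s-\{0,L_{s-1}\}.
\]
Then $|F_s|\le2\cdot3^{s-1}$, $|E_s|\le3^s$, and $F_s\subset E_s\subset(-2L_{s-1},2L_{s-1})$.

Call a block of $N$, of stage $s$, type $\tau$ and anchor $t$, \emph{matched} if $N'$ has a block of type $\tau$ anchored in $t+E_s$. Let $\mu_s$ be the sum of $|\tau|$ over the matched blocks of stage $s$ anchored in $[0,n)$. The quantity to be bounded is at most $\E\mu_0$.

Since $|g_i|\ge12$, we have $u_\tau\le12^{-s}$ for types of stage $s$. The assumed independence therefore gives
\begin{equation}\label{top}
\E\mu_k\le n\sum_{\tau\text{ of stage }k}|\tau|\cdot\lambda u_\tau\cdot3^k\lambda u_\tau\le\lambda^2n .
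\end{equation}
We shall prove that, for every coupling and every $s\ge1$,
\begin{equation}\label{step}
\E\mu_{s-1}\le\E\mu_s+2\eta_s\lambda n+\lambda L_s .
\end{equation}
As $\sum_s2\eta_s=1/4$ and $\sum_{s\le k}L_s\le2L_k$, the bounds \eqref{top} and \eqref{step} imply (b).

\medskip
{\it Step 1. Deceptive positions.} Let $\tau=(\tau',g)$ have stage $s$. Call $(\tau,t)$ \emph{deceptive} if both of the following hold:
\begin{itemize}
\item $N'$ has no block of type $\tau$ anchored in $t+E_s$;
\item for at least $\eta_s|g|$ indices $a\in g$, $N'$ has a block of type $\tau'$ anchored in
\[
T_a:=t+10L_{s-1}a+F_s .
\]
\end{itemize}
This event depends on $N'$ alone, so its probability does not depend on the coupling.

If the child with index $a$ of a block of $N$ at $(\tau,t)$ is matched, then its partner is anchored in $T_a$, by \eqref{child}. So an unmatched block at a position that is not deceptive has fewer than $\eta_s|g|$ matched children. A block of stage $s-1$ anchored in $[0,n)$ has its parent anchored in $(-L_s,n)$. Consequently
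\begin{equation}\label{step2}
\E\mu_{s-1}\le\E\mu_s+\lambda L_s+\eta_s\lambda n+\sum_{t=0}^{n-1}\ \sum_{\tau\text{ of stage }s}|\tau|\,\E\big[W_{\tau,t};\ (\tau,t)\text{ deceptive}\big].
\end{equation}

{\it Step 2. One particle meets at most $20$ of the sets $T_a$.} Fix $(\tau,t)$. If $\Lambda$ has a block of type $\tau$ anchored in $t+E_s$, put $f(\Lambda)=0$. Otherwise let $f(\Lambda)$ be the number of $a\in g$ such that $\Lambda$ has a block of type $\tau'$ anchored in $T_a$. We claim that $f\le20$.

All the sets $T_a$ lie in one interval of length $2L_s$. By (B1), the blocks counted by $f(\Lambda)$ therefore have a common parent, say of type $(\tau',g')$ and with anchor $t'$. If its child with index $a'$ is anchored in $T_a$, then
\[
t'-t+10L_{s-1}(a'-a)\in E_s .
\]
The diameter of $E_s$ is less than $4L_{s-1}$. So $h=a'-a$ is the same for all such pairs, and $f(\Lambda)\le|g\cap(g'-h)|$.

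If $g'=g$ and $h=0$, then the parent has type $\tau$ and $t'\in t+E_s$, so $f(\Lambda)=0$. In all other cases (P2) proves the claim.

\medskip
{\it Step 3. Deceptive positions are rare.} Let $N'(f)$ be the sum of $f$ over the particles of $N'$. Its mean is at most
\[
\lambda|g|\,|F_s|\,u_{\tau'}\le2\lambda|g|\,4^{1-s}=:\bar m .
\]
Since $0\le f\le20$, we have $\E e^{\theta N'(f)}\le\exp\{\bar m(e^{20\theta}-1)/20\}$ for $\theta\ge0$. Optimizing in $\theta$ gives
\[
\P(N'(f)\ge x)\le(e\bar m/x)^{x/20},\qquad x\ge\bar m .
\]
If $(\tau,t)$ is deceptive, then $N'(f)\ge x:=\eta_s|g|$. For this $x$ we have $e\bar m/x\le32e\lambda\le\sqrt\lambda$, because $\lambda\le10^{-4}$. Thus
\[
\P\big((\tau,t)\text{ deceptive}\big)\le\lambda^{\eta_s|g|/40}.
\]

Now $\E W_{\tau,t}^2\le1$, and $\eta_s|g|/80\ge2$ by \eqref{Ks}. The Cauchy--Schwarz inequality gives
\[
\E\big[W_{\tau,t};\ (\tau,t)\text{ deceptive}\big]\le\lambda^{\eta_s|g|/80}\le\lambda e^{-\eta_s|g|/80}.
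\]
By \eqref{Ks}, $|g|e^{-\eta_s|g|/80}\le e^{-|g|/K_s}$. Also $|\tau|\le L_{s-1}|g|$. So, by (P3) and \eqref{Ks}, the inner sum in \eqref{step2} is at most
\[
\lambda R_{s-1}L_{s-1}\sum_{g\in\cC_s}e^{-|g|/K_s}\le\frac{\lambda R_{s-1}L_{s-1}}{K_s}\le\eta_s\lambda .
\]
This proves \eqref{step}. \qed

\pf{Proposition \ref{tail}}
Consider the variables $F=e^{-N(f)}$, where $f\ge0$ depends only on $(v,\Lambda^0\cap I)$ for some finite $I$, and vanishes unless $|v|>\epsilon$ and $\Lambda^0\cap I\ne\emptyset$. They are closed under multiplication and generate $\cF_\Z$. Hence they span a dense subspace of $L^2(\cF_\Z)$. By martingale convergence, it suffices to show that
\begin{equation}\label{var}
{\rm Var}\,\E[F\mid\cF_O]\le\exp\big(2^{-k}|I|^2\varrho\{|v|>\epsilon\}\big)-1
\end{equation}
for every $k$ and every finite $O$ at distance more than $L_k$ from $I$.

Only traces on $I\cup O$ are involved, so we may replace $\bar\nu$ by $\nu^{(s)}$ with $s\ge k$ large. For each particle, reveal $v$, the type, the anchor, and all the coins except those inside the blocks of stage $k$ whose range meets $I$. Those blocks do not meet $O$, so the revealed data determine $\cF_O$. The remaining coins are independent marks of the revealed Poisson process.

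The conditional expectation of $F$ given the revealed data is therefore $\prod(1-a)$. The product is over the particles, and $a$ is the conditional mean of $1-e^{-f}$ for the given particle. By (B1) and (B2), $0\le a\le2^{-k}|I|$. Also $\int a\le|I|\,\varrho\{|v|>\epsilon\}$, where the integral is with respect to the intensity. The exponential formula for Poisson processes gives
\[
\E\prod(1-a)^2=(\E F)^2\exp\int a^2 .
\]
Since $\E F\le1$, this yields \eqref{var}. \qed

\bigskip
The following lemma is a form of the known extremality property of Bernoulli processes; compare \cite{MS}. We include its short proof.

\begin{lemma}\label{ext}
Let $\xi$ be a $\{0,1\}$-valued sequence that is a function of $N$ and is a factor of i.i.d. For each $\epsilon>0$ there is $\beta>0$ such that the following holds for all large $n$. If $V$ is a discrete function of $N$ with $H(V)\le\beta n$, then two copies $N,N'$ can be coupled so that $V,V'$ are independent and $\sum_{t=0}^{n-1}\P(\xi_t\ne\xi_t')\le\epsilon n$.
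\end{lemma}

\noindent{\bf Proof.}
On an enlarged probability space, write $\xi_t=\phi((U_{t+i})_i)$ with $U$ i.i.d. Choose $m$ and a stationary coding $\hat\xi_t$, depending only on $U_{t-m},\dots,U_{t+m}$, such that $\P(\hat\xi_t\ne\xi_t)\le\epsilon/4$. Let $n\ge2m$ and $U^*=(U_i)_{-m\le i<n+m}$.

We have $\E D(\cL(U^*\mid V)\,\|\,\cL(U^*))\le H(V)\le\beta n$. By (F3) and Jensen's inequality, the laws $\cL(U^*\mid V)$ and $\cL(U^*)$ can be coupled so that on average at most $n\sqrt\beta$ coordinates differ.

Draw $V$ and $V'$ independently. Glue the two corresponding couplings along a common sample of $\cL(U^*)$. Then complete each side to a copy of $(N,U)$, using the conditional law given $(V,U^*)$. Each coordinate of $U^*$ affects at most $2m+1$ of the $\hat\xi_t$. The expected number of $t\in[0,n)$ with $\xi_t\ne\xi'_t$ is therefore at most $\epsilon n/2+2(2m+1)n\sqrt\beta$. Take $\beta$ small. \qed

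\pf{Theorem \ref{B}}
Choose the patterns stage by stage. At stage $s$, take an integer $K_s$ satisfying \eqref{Ks}. Apply Lemma \ref{code} to $\gamma(h)=\gamma_{12L_{s-1}h}$, which satisfies its hypothesis because $\gamma_k$ is monotone. The resulting $(\cC_s)$ is separated. In Proposition \ref{exist} we have $|k|<12L_{s-1}|h|$, so (P1) gives $r(k)\le\gamma_{|k|}$ for $k\ne0$. Thus the process \eqref{X} has the required decay in both models.

\medskip
(a) Take the rigid model. For every $B$ and every $s$, the sequence $Y$ in \eqref{W} is a stationary coding of the counts $W_{\tau,t}$ of stage $s$. By Proposition \ref{key}(a), its entropy is at most $(\lambda+2)\eta_s$ for every $s$. Hence it is zero.

The process $X$ is measurable with respect to the join of countably many such sequences, obtained from a generating family of sets $B$ bounded away from $0$. So $X$ has zero entropy. Every finite-valued function of $X_0$ is then determined by its own past, and hence $X_0$ is a function of $(X_t)_{t<0}$.

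\medskip
(b) Take the flexible model. The tail is trivial by Proposition \ref{tail}. We first choose $B$, with $\lambda=\varrho(B)\le10^{-4}$, and a $\{0,1\}$-valued function $\xi_t$ of $X_t$ such that
\begin{equation}\label{xi}
\P\big(\xi_t\ne\1\{Y_t\ge1\}\big)\le\lambda/10 .
\end{equation}

In the Poisson case take $B=\{1\}$ and $\xi_t=\1\{X_t\ge1\}$.

In the stable case take $B=\{|v|>u\}$ and $\xi_t=\1\{|X_t|>u\}$. As $u\to\infty$, both $\P(|X_t|>u)$ and $\P(Y_t\ge1)$ are asymptotic to $\lambda$. For any $\theta>0$, both events contain the following one: exactly one particle present at $t$ has $|v|>u$, this particle has $|v|>(1+\theta)u$, and the others add up to at most $\theta u$ in absolute value. Its probability is asymptotic to $(1+\theta)^{-\alpha}\lambda$. The symmetric difference of the two events thus has probability $o(\lambda)$, and \eqref{xi} holds for large $u$.

Suppose that $X$ is a factor of i.i.d. Then so is $\xi$. Let $\beta$ be given by Lemma \ref{ext} for $\epsilon=\lambda/10$, and fix $k$ with $(\lambda+2)\eta_k<\beta$. By Proposition \ref{key}(a), $H(V_{k,n})\le\beta n$ for large $n$. Lemma \ref{ext} and \eqref{xi} give a coupling in which $V_{k,n}$ and $V'_{k,n}$ are independent and
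\[
\sum_{t=0}^{n-1}\P(Y_t\ge1,\ Y_t'=0)\le\frac{3\lambda}{10}\,n .
\]
By Proposition \ref{key}(b), the same sum is at least
\[
\Big(1-e^{-\lambda}-\frac\lambda4-\lambda^2\Big)n-2\lambda L_k\ge\frac{7\lambda}{10}\,n-2\lambda L_k .
\]
This is a contradiction for large $n$. \qed

\pf{Corollary \ref{C}}
Under (i), monotonicity shows that $k\gamma_k/\log k$ is bounded. So $\gamma_k\le k^{-1/2}$ for large $k$, and then $\Phi(\gamma_k)\le2\gamma_k/\log k$. Theorem \ref{A} gives (ii). Clearly (ii) implies (iii) and (iv). If (i) fails, then Theorem \ref{B}(b) contradicts (iii), and Theorem \ref{B}(a) contradicts (iv). \qed

\pf{Theorem \ref{D}(b)}
Use the flexible model with one pattern at each stage, namely $g_s=\{2^i:0\le i<K_s^2\}$, where $K_s$ satisfies \eqref{Ks}. The nonzero differences in $g_s$ are all distinct, so $(\cC_s)$ is separated. Let $\mathsf n$ be the image of $10^{-4}\bar\nu$ under $\Lambda\mapsto\Lambda^0$, and let $T$ be the shift.

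The $\sigma$-algebra of the suspension is $\cF_\Z$. Proposition \ref{tail}, applied to $\cF_{(-\infty,0]}$, shows that the suspension is Kolmogorov. In particular it is ergodic, so $\mathsf n$ is infinite. The proof that $X$ is not a factor of i.i.d.\ in Theorem \ref{B}(b) did not use (P1). Hence the suspension is not Bernoulli.

Almost every $\Lambda^0$ is infinite, so almost every orbit visits the finite measure set $A=\{0\in\Lambda^0\}$ infinitely often. Thus $T$ is conservative, and the translates of $A$ cover the space.

It remains to prove ergodicity. Let $\mathsf P$ be the restriction of $\bar\nu$ to $A$, which is a probability. For a $\mathsf P$-integrable function $\psi$ of $\Lambda^0$, let $M_s\psi$ be the average of $\psi(\Lambda^0-x)$ over the points $x$ of the block of stage $s$ that contains $0$. Shift invariance gives $\int M_s\psi\,d\mathsf P=\int\psi\,d\mathsf P$. So $M_s$ is a contraction of $L^1(\mathsf P)$.

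Suppose that $\psi$ depends only on $\Lambda^0\cap[-8L_k,8L_k]$. By (B1), for $s>k$ the function $M_s\psi$ is an average of bounded i.i.d.\ variables, one for each descendant of stage $k$. So $M_s\psi\to\int\psi\,d\mathsf P$ in $L^1$ as $s\to\infty$. By density, this holds for every $\psi$. An invariant $\psi$ satisfies $M_s\psi=\psi$, so it is constant on $A$, and hence almost everywhere. \qed

\end{document}
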